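\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\rad}{\operatorname{rad}}
\numberwithin{equation}{section}

\begin{document}

\title{Covering all integers by positive diagonal binary quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $z(n)$ be the least positive integer $z$ such that $n=x^2+zy^2$. We prove that $z(n)\leq n^{1/2-c/\log\log n}$ for every large $n$, which goes beyond the trivial bound $2\sqrt n$. We also prove that the conjectured bound $\exp(O(\log n/\log\log n))$ holds with a power-saving exceptional set. Both results use the recently established quasi-Riemann hypothesis. Without using it, we prove the cutoff conjecture of Green and Soundararajan and identify the limiting distribution.
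\end{abstract}

\maketitle

\section{Introduction}

The values of a single form $x^2+zy^2$ have density zero. Landau \cite{La}, for $z=1$, and Bernays \cite{Be}, in general, showed that their number up to $X$ is asymptotic to a constant times $X(\log X)^{-1/2}$. To measure how many of these forms are needed together, put
\[
z(n)=\min\{z\geq 1: n=x^2+zy^2 \text{ for some } x,y\in\ZZ\},
\]
\[
N(X,Z)=\#\{n\leq X: z(n)\leq Z\},\qquad E(X,Z)=\#\{n\leq X: z(n)>Z\}.
\]
Hanson and Vaughan \cite{HV} proved that $N(X,Z)\gg X$ for $Z=\log X\log\log X$. Diao \cite{Di} gave a shorter proof that needs only prime values of $z$. Green and Soundararajan \cite{GS} then located the threshold. If $Z=(\log X)^{\log 2}\,2^{\alpha\sqrt{\log\log X}}$, then $N(X,Z)/X$ tends to the Gaussian distribution function at $\alpha$.

Much less is known about covering \emph{all} integers. Taking $y=1$ gives $z(n)\leq 2\sqrt n$. Green and Soundararajan posed the problem of going beyond this bound, and they conjectured that
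\begin{equation}\label{conj}
z(n)\leq \exp\big(O(\log n/\log\log n)\big).
\end{equation}
Soundararajan and Vargas \cite{SV} showed under GRH that \eqref{conj} would be best possible. They also obtained upper bounds of this size when arbitrary binary forms are allowed. For the forms $x^2+zy^2$, as far as we know, the trivial bound has not been improved. Our first result improves it.

\begin{theorem}\label{all}
There is an absolute constant $c>0$ such that every sufficiently large integer $n$ can be written as $x^2+zy^2$ with positive integers $x,y,z$ and
\[
z\leq n^{1/2-c/\log\log n}.
\]
\end{theorem}

This is not a saving of a fixed power of $n$, and \eqref{conj} remains open. We can, however, prove \eqref{conj} outside a very thin set.

\begin{theorem}\label{tail}
There are absolute constants $c,C>0$ such that, for large $X$ and $(\log X)^C\leq Z\leq\exp(c\log X/\log\log X)$, we have
\[
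\log\frac{X}{E(X,Z)}\asymp \log Z\cdot\log\frac{\log Z}{\log\log X}.
\]
The upper bound for $E(X,Z)$ holds even if only prime values of $z$ are allowed.
\end{theorem}

Thus the forms $x^2+py^2$ with $p\leq\exp(c\log X/\log\log X)$ prime represent all but $O(X^{1-c'})$ integers up to $X$, for some $c'>0$. On the other hand $E(X,Z)=X^{1-o(1)}$ whenever $\log Z=o(\log X/\log\log X)$. So the scale in \eqref{conj} is exactly the one at which a power saving begins.

Our last result concerns typical integers. Let $\mathcal A(X,k)=\{n\leq X:\Omega(n)=k\}$. For $k$ close to $\log\log X$, Green and Soundararajan showed that $z(n)$ lies between $k^{-4}2^k$ and $k^32^k$ for almost all $n\in\mathcal A(X,k)$. They conjectured that the proportion with $z(n)\leq\beta\sqrt k\,2^k$ tends to a limit $p(\beta)\in(0,1)$, where $p(\beta)\to0$ as $\beta\to0$ and $p(\beta)\to1$ as $\beta\to\infty$.

To describe the limit, define for non-zero $\xi\in\ZZ_p$
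\[
\sigma_p(\xi)=\frac{p}{p-1}\operatorname{vol}\{z\in\ZZ_p:\ p^2\nmid z,\ \ \xi=x^2+zy^2\text{ is soluble in }\ZZ_p\}.
\]
We have $0<\sigma_p(\xi)\leq1+1/p$, where positivity comes from solutions with $x=0$. If $p$ is odd and $\xi=p^v\xi'$ with $\xi'$ a unit, then
\begin{equation}\label{sigma}
\sigma_p(\xi)=1+\frac{1+(\xi'/p)}{2p}\quad(v\text{ even}),\qquad
\sigma_p(\xi)=\frac12\Big(1+\frac1p\Big)\quad(v\text{ odd}).
\end{equation}
For $\xi=(\xi_p)\in\widehat\ZZ=\prod_p\ZZ_p$ we put
\[
\Sg(\xi)=\frac{2}{\sqrt{\pi\log2}}\prod_p 2^{v_p(\xi_p)}\sigma_p(\xi_p)\Big(1-\frac1p\Big)^{1/2}.
\]
By \eqref{sigma} and Kolmogorov's three-series theorem, the product converges to a positive number for almost every $\xi$ with respect to Haar measure.

\begin{theorem}\label{cutoff}
Fix $\beta>0$. Let $X\to\infty$ and $k\sim\log\log X$. Then
\[
\frac{\#\{n\in\mathcal A(X,k): z(n)\leq\beta\sqrt k\,2^k\}}{\#\mathcal A(X,k)}\longrightarrow 1-\int_{\widehat\ZZ}e^{-\beta\Sg(\xi)}\,d\xi .
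\]
In particular, the cutoff conjecture of Green and Soundararajan is true.
\end{theorem}

\subsection{Preliminaries}
We use the following recent result.

\begin{theorem}[Quasi-Riemann hypothesis]\label{QRH}
There is an absolute constant $\delta\in(0,1/8]$ such that $L_K(s,\chi)\neq0$ for $\mathrm{Re}(s)>1-\delta$, for every number field $K$ and every Hecke character $\chi$ of $K$ of finite order.
\end{theorem}

For Dirichlet $L$-functions this is due to OpenAI \cite{OA}, with $\delta=1/8$. For general $K$ it is due to Cureton and Thorner \cite{CT}, with $\delta=1/32$, and Liu \cite[Main theorem]{Li} showed that $\delta=1/8$ is admissible. These works are preprints, so we record where they enter. Theorem \ref{all} uses only $K=\QQ$. Theorem \ref{tail} also uses multiquadratic fields. Theorem \ref{cutoff} does not use them. Any fixed $\delta$ suffices.

By the explicit formula, Theorem \ref{QRH} gives
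\begin{equation}\label{PNT}
\sum_{p\leq T}\chi(p)\log p=1_{\chi=\chi_0}\,T+O\big(T^{1-\delta}\log^2(qT)\big)
\end{equation}
for every Dirichlet character $\chi$ modulo $q$ and every $T\geq2$.

For an odd prime $z$, let $K_z=\QQ(\sqrt{-z})$, with class group $\mathcal C_z$ and class number $h_z$. For $\chi\in\widehat{\mathcal C_z}$ we write $a(n,\chi)=\sum_{\mathcal N\mathfrak a=n}\chi(\mathfrak a)$. This function is real and multiplicative, and $|a(n,\chi)|\leq\tau(n)$. The number of principal ideals of norm $n$ is
\begin{equation}\label{split}
r(n,z)=\frac1{h_z}\sum_{\chi^2=1}a(n,\chi)+\frac1{h_z}\sum_{\chi^2\neq1}a(n,\chi)=:g(n,z)+f(n,z).
\end{equation}
There is one real character if $z\equiv3\pmod4$, and there are two if $z\equiv1\pmod 4$. By orthogonality, $h_zg(n,z)$ is at least the number of ideals of norm $n$ in the principal genus. In particular $g(n,z)\geq0$.

\subsection{General strategy}
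For Theorem \ref{all} we need a root of $x^2\equiv n\pmod{y^2}$ whose distance below $\sqrt n$ is a small fraction of $y^2$. We have no control over the position of any single root. We therefore look for a modulus whose roots leave no large gap anywhere. Take $y=q\ell$, where $q$ has many prime factors and $\ell$ is prime. The prime $\ell$ translates the roots modulo $q^2$ by an unknown amount and dilates them by $\ell^{-2}$. Translation does not change gaps, and we can prescribe the dilation by choosing $\ell$ in a residue class. The next proposition supplies a good dilation.

\begin{prop}\label{dilate}
Let $q$ be a product of $w\geq1$ distinct odd primes $p$, each with $(n/p)=1$. Let $\mathcal R$ be the set of roots of $\nu^2\equiv n\pmod{q^2}$. There is an integer $u$ coprime to $q$ such that the points $u^2\nu/q^2$, $\nu\in\mathcal R$, meet every arc of $\RR/\ZZ$ of length $C_0w^22^{-w/2}$. Here $C_0\geq1$ is an absolute constant.
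\end{prop}

The mean square estimate behind it goes back to Hooley \cite{Ho}; see also Kowalski and Soundararajan \cite{KS}.

The papers \cite{HV,Di,GS} rest on second moments, which save at most a fixed power of $Z$. For Theorem \ref{tail} we take a moment of $\sum_zf(n,z)$ whose order may be a constant multiple of $\log\log X$. This leads to the Dirichlet series
\begin{equation}\label{Diri}
\mathcal D(s)=\sum_{n=1}^\infty\alpha(n)n^{-s},\qquad \alpha(n)=a(n,\chi_1)\cdots a(n,\chi_{2m}).
\end{equation}
For two factors, Diao \cite{Di} compared this series with an $L$-function of a biquadratic field. We follow his comparison, now with fields of unbounded degree.

\begin{prop}\label{mean}
There is a constant $\eta\in(0,1/4]$ with the following property. Let $X$ be large, $4^m\leq(\log X)^\eta$ and $Z^{2m}\leq X$. Let $z_1,\dots,z_{2m}\leq Z$ be odd primes, not necessarily distinct, and let $\chi_i\in\widehat{\mathcal C_{z_i}}$. Suppose that, for some $z\in\{z_1,\dots,z_{2m}\}$, none of the characters $\prod_{i:\,z_i=z}\chi_i^{\pm1}$ is real. Then
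\[
\sum_{n=1}^\infty\alpha(n)e^{-n/X}\ll X^{1-\delta/4},
\]
with an absolute implied constant.
\end{prop}

For Theorem \ref{cutoff} we divide $\mathcal A(X,k)$ into pieces on which the larger prime factors of $n$ are independent. On each piece local solubility almost always implies solubility. We then show that the number of locally admissible $z$ has a mixed Poisson distribution.

\begin{notation}
We write $s=\sigma+it$, $e(\theta)=e^{2\pi i\theta}$ and $\chi_d=(\frac d\cdot)$. The letters $p$ and $\ell$ denote primes. The $B$-fold divisor function is $\tau_B$, and $\rad(a)$ is the product of the primes dividing $a$. We regard $\delta$ as an absolute constant.
\end{notation}

\section{Proof of Proposition \ref{dilate} and Theorem \ref{all}}

\begin{proof}[Proof of Proposition \ref{dilate}]
By the Chinese remainder theorem there are integers $b_p$, with $p\nmid b_p$, such that the points $\nu/q^2$ are the $2^w$ sums $\sum_{p\mid q}\pm b_p/p^2$ modulo $1$. Hence
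\[
S(h,u):=2^{-w}\sum_{\nu\in\mathcal R}e\Big(\frac{hu^2\nu}{q^2}\Big)=\prod_{p\mid q}\cos\frac{2\pi hu^2b_p}{p^2}.
\]
Choose $u$ uniformly in $(\ZZ/q^2\ZZ)^\times$, so that the factors are independent. If $p\nmid h$, then $e(2hu^2b_p/p^2)$ has mean zero, as one sees by replacing $u$ with $u+pv$ and summing over $v$ modulo $p$. The square of the factor at such a prime therefore has mean $1/2$. It follows that
\[
\EE|S(h,u)|^2\leq2^{\omega(h)-w}\qquad(h\geq1).
\]
By the Erd\H os--Tur\'an inequality, the discrepancy of the points $u^2\nu/q^2$ has mean
\[
\ll 2^{-w}+\sum_{h\leq2^w}\frac{\EE|S(h,u)|}{h}\ll2^{-w/2}\sum_{h\leq2^w}\frac{\tau(h)}h\ll w^22^{-w/2}.
\]
For some $u$ the discrepancy is at most its mean. Every arc longer than the discrepancy contains one of the points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
Let $\psi=\chi_{4n}$, a character modulo $4n$. Then $\psi(p)^2+\psi(p)$ equals $2$ if $p$ is odd and $(n/p)=1$, and it equals $0$ otherwise. Put $P=(\log n)^{3/\delta}$. By \eqref{PNT},
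\[
\sum_{p\leq P}\big(\psi(p)^2+\psi(p)\big)\log p\geq P-O(P^{1-\delta}\log^2n)\geq P/2.
\]
So more than $\log n$ odd primes $p\leq P$ satisfy $(n/p)=1$. Let $q$ be the product of
\[
w=\Big\lfloor\frac{\delta\log n}{40\log P}\Big\rfloor=\Big\lfloor\frac{\delta^2\log n}{120\log\log n}\Big\rfloor
\]
of them. Then $q^2\leq n^{\delta/20}$. Take $u$ from Proposition \ref{dilate}, and put $\gamma=C_0w^22^{-w/2}$. For large $n$ we have $q^{-2}\leq\gamma<1$.

Let $L=n^{1/8}$. Since $(q,2n)=1$, the characters $\psi\chi$ and $\psi^2\chi$ are non-principal for every non-principal $\chi$ modulo $q^2$. Orthogonality and \eqref{PNT} give
\[
\sum_{\substack{\ell\leq L\\ u\ell\equiv1\ (\mathrm{mod}\ q^2)}}\big(\psi(\ell)^2+\psi(\ell)\big)\log\ell\geq\frac{L}{\varphi(q^2)}-O(L^{1-\delta}\log^2n)>0.
\]
Fix an odd prime $\ell\leq L$ with $(n/\ell)=1$ and $u\ell\equiv1\pmod{q^2}$. By Hensel's lemma there is an integer $x_0$ with
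\[
x_0^2\equiv n\pmod{\ell^2},\qquad \sqrt n-\ell^2\leq x_0<\sqrt n.
\]
The arc of length $\gamma$ ending at $u^2x_0/q^2$ contains $u^2\nu/q^2$ for some $\nu\in\mathcal R$. Thus $u^2(x_0-\nu)\equiv b\pmod{q^2}$ for an integer $b$ with $0\leq b\leq\gamma q^2$. Put
\[
x=x_0-\ell^2b,\qquad y=q\ell.
\]
Then $x\equiv\nu\pmod{q^2}$ and $x\equiv x_0\pmod{\ell^2}$, so $y^2\mid n-x^2$. Moreover
\[
0<\sqrt n-x\leq\ell^2(1+\gamma q^2)\leq2\gamma y^2.
\]
Since $y^2\leq n^{1/3}$, we have $x>0$. Hence $z=(n-x^2)/y^2$ is a positive integer, and $z\leq4\gamma\sqrt n$. The theorem follows with $c=\delta^2/400$.
\end{proof}

\begin{remark}
Without Theorem \ref{QRH}, the same argument gives $z(n)\leq n^{1/2-c(\epsilon)/\log\log n}$ for all but $O_\epsilon(X^\epsilon)$ integers $n\leq X$. Indeed, take $\delta$ small in terms of $\epsilon$, and write $n=n_0n_1^2\in(X/2,X]$ with $n_0$ square-free. If $n_1>X^{\epsilon/2}$, use $z(n)\leq2\sqrt{n_0}$. By \cite[Theorem 12.2]{Mo}, only $O(X^{16\delta})$ primitive characters of conductor at most $X^2$ have a zero with $\sigma>1-\delta$, $|t|\leq X$. Discard those remaining $n$ for which $n_0$ divides one of these conductors. For the other $n$, \eqref{PNT} holds with $T\leq X$ for all the characters $\psi\chi$, since their conductors are multiples of $n_0$. The terms with $\psi^2$ are handled by the prime number theorem and by Linnik's theorem \cite[Corollary 18.8]{IK}. The latter gives the sufficient lower bound $\gg Lq^{-3}$.
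\end{remark}

\section{Analytic properties of the Dirichlet series (\ref{Diri})}

We prove Proposition \ref{mean}. Let $K$ be the compositum of the fields $K_{z_i}$, let $d=[K:\QQ]$, and let $B=4^m$. For $\be\in\{\pm1\}^{2m}$ define a character of the class group of $K$ by
\[
\chi_\be(\mathfrak A)=\prod_{i=1}^{2m}\chi_i\big(\mathcal N_{K/K_{z_i}}\mathfrak A\big)^{e_i}.
\]

\begin{lemma}\label{nontriv}
None of the characters $\chi_\be$ is trivial.
\end{lemma}

\begin{proof}
Let $z$ be as in Proposition \ref{mean}, and put $\psi=\prod_{i:\,z_i=z}\chi_i^{e_i}$. Then $\psi^2\neq1$. The distinct numbers among the $-z_i$ are independent modulo squares. So some $\rho\in\mathrm{Gal}(K/\QQ)$ is non-trivial on $K_z$ and trivial on each $K_{z_i}$ with $z_i\neq z$. Conjugation inverts $\mathcal C_z$, whence
\[
\chi_\be(\mathfrak A)\chi_\be(\rho\mathfrak A)^{-1}=\psi^2(\mathcal N_{K/K_z}\mathfrak A).
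\]
Every quadratic extension of $K_z$ inside $K$ ramifies above some $z_i\neq z$. Hence $K/K_z$ has no non-trivial unramified subextension. By class field theory the norm is surjective on class groups \cite[Theorem 10.1]{Wa}. The right side is therefore not identically $1$.
\end{proof}

By Lemma \ref{nontriv} and Theorem \ref{QRH}, the function $\lambda_\be(s)=d^{-1}\log L_K(s,\chi_\be)$ is holomorphic for $\sigma>1-\delta$.

\begin{lemma}\label{logL}
There is a constant $\kappa\in(0,1)$ such that
\[
\lambda_\be(s)\ll\log^{1-\kappa}\big(X(|t|+2)\big)\qquad(\sigma\geq1-\delta/2).
\]
\end{lemma}

\begin{proof}
The Euler product gives $|\lambda_\be(s)|\leq\log\zeta(3/2)$ for $\sigma\geq3/2$. By the conductor-discriminant formula, $|\Delta_K|\leq(4Z^{2m})^d\leq(4X)^d$. Rademacher's convexity bound \cite[Theorem 5]{Ra}, which is uniform in the field, gives
\[
|L_K(s,\chi_\be)|\leq|\Delta_K|\big(C_1(|t|+2)\big)^d\qquad(\sigma\geq1/2)
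\]
with $C_1$ absolute. So $\mathrm{Re}\,\lambda_\be\leq O(\log(X(|t|+2)))$ in the open disc with centre $2+it$ and radius $1+\delta$. By the Borel--Carath\'eodory theorem, $|\lambda_\be|$ satisfies the same bound in the concentric disc of radius $1+3\delta/4$. Now apply Hadamard's three circles theorem with radii $1/2$, $1+\delta/2$ and $1+3\delta/4$.
\end{proof}

\begin{lemma}\label{factor}
We have $\mathcal D(s)=G(s)\exp\big(\sum_\be\lambda_\be(s)\big)$, where $G$ is holomorphic and $|G(s)|\leq\exp(O(B^3))$ for $\sigma>3/4$.
\end{lemma}

\begin{proof}
We claim that, for $p\nmid2z_1\cdots z_{2m}$,
\begin{equation}\label{atp}
\alpha(p)=\frac1d\sum_\be\sum_{\mathcal N\mathfrak P=p}\chi_\be(\mathfrak P).
\end{equation}
If $p$ is inert in some $K_{z_i}$, both sides vanish. Otherwise $K$ has $d$ primes $\mathfrak P$ of norm $p$. For each of them $a(p,\chi_i)=(\chi_i+\overline{\chi_i})(\mathcal N_{K/K_{z_i}}\mathfrak P)$, and so $\alpha(p)=\sum_\be\chi_\be(\mathfrak P)$. This proves \eqref{atp}.

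Regard Euler factors as power series in $p^{-s}$. We have $|\alpha(n)|\leq\tau(n)^{2m}\leq\tau_B(n)$, so the factor of $\mathcal D$ is majorized coefficientwise by $(1-p^{-s})^{-B}$. The same is true of the factor of $\exp(-\sum_\be\lambda_\be)$. Their product $G_p$ is thus majorized by $(1-p^{-s})^{-2B}$.

This gives $|G_p(s)|\leq e^{O(B)}$ for $\sigma>3/4$. We use this bound for the $O(B^2)$ primes with $p\leq B^2$ or $p\mid2z_1\cdots z_{2m}$. For all other primes the linear term of $G_p$ vanishes by \eqref{atp}, and $G_p(s)=1+O(B^2p^{-3/2})$. Hence $G=\prod_pG_p$ has the stated properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mean}]
Take $\eta=\min(\kappa/2,1/4)$. There are $B\leq(\log X)^\eta$ vectors $\be$. By Lemmas \ref{logL} and \ref{factor}, $\mathcal D$ is holomorphic for $\sigma>1-\delta$, and for large $X$ we have
\[
|\mathcal D(s)|\leq\big(X(|t|+2)\big)^{\delta/4}\qquad(\sigma\geq1-\delta/2).
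\]
The sum in the proposition equals $\frac1{2\pi i}\int_{(2)}\mathcal D(s)\Gamma(s)X^s\,ds$. Moving the line of integration to $\sigma=1-\delta/2$ gives the result.
\end{proof}

\section{Proof of Theorem \ref{tail}}

We take $c=\delta/108$ and $C$ sufficiently large. Put $U=\log Z/\log\log X$. Then $C\leq U\leq\log X$ and $\log Z\log U\leq c\log X$.

\subsection{The upper bound for $E(X,Z)$}
Let $m$ be the largest integer with $B=4^m\leq U^\eta$. Then $m\asymp\log U$, $m\geq4/\delta$ and $Z^{2m}\leq X^c$. Using $e^{-n/X}\ll(X/n)^{1+1/\log X}$, we find that
\begin{equation}\label{tauB}
\sum_{n=1}^\infty\tau_B(n)e^{-n/X}\ll X(2\log X)^B\leq XZ^{1/100}.
\end{equation}
For $b\in\{1,5,7\}$ let $\mathcal S_b$ be the set of primes $z\in(Z/2,Z]$ with $z\equiv b\pmod8$.

\begin{lemma}\label{moment}
We have
\[
\sum_{n\leq X}\Big(\sum_{z\in\mathcal S_b}f(n,z)\Big)^{2m}\ll X(2m)^{2m}Z^{2m/3+1/100}.
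\]
\end{lemma}

\begin{proof}
By positivity we may insert the weight $e^{-n/X}$ and sum over all $n$. Expanding by \eqref{split} gives a sum over tuples $(z_i,\chi_i)_{i\leq2m}$ with every $\chi_i$ non-real. A tuple contributes $\sum_n\alpha(n)e^{-n/X}$ times the weight $\prod_ih_{z_i}^{-1}$. The total weight is at most $Z^{2m}$. So the tuples covered by Proposition \ref{mean} contribute $O(Z^{2m}X^{1-\delta/4})=O(X)$.

In any other tuple, no prime occurs exactly once. If a prime occurs exactly twice, its characters $\chi,\chi'$ satisfy $\chi'^2=\chi^{\pm2}$, which leaves at most four choices of $\chi'$ for each $\chi$. Partition the indices according to the value of $z_i$. There are at most $(2m)^{2m}$ partitions. A block of size two has total weight at most $4\sum_{z\in\mathcal S_b}h_z^{-1}\leq Z^{2/3}$, by Siegel's theorem. A block of size $j\geq3$ has total weight at most $Z\leq Z^{j/3}$. These tuples therefore have total weight at most $(2m)^{2m}Z^{2m/3}$. We bound each of their sums over $n$ by \eqref{tauB}.
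\end{proof}

Let $n\leq X$ with $4\nmid n$. Much as in \cite{GS}, we set $b=7$ if $n$ is odd, $b=1$ if $n\equiv2\pmod8$, and $b=5$ if $n\equiv6\pmod8$. If $z\in\mathcal S_b$ and $r(n,z)>0$, then $x^2+zy^2$ represents $n$. This is clear for $b=1,5$. For $b=7$ we obtain $4n=x^2+zy^2$ with $x\equiv y\pmod2$, and $x,y$ are even because $8\nmid4n$.

\begin{lemma}\label{genus}
For such $n$ and $b$, if $2^{\omega(n)}\leq Z^{\delta/2}$, then $\sum_{z\in\mathcal S_b}g(n,z)\geq Z^{2/5}$.
\end{lemma}

\begin{proof}
Let $n'$ be the odd part of $n$. Suppose that $z\in\mathcal S_b$ and that every prime factor of $n'$ splits in $K_z$. Then there are at least $2^{\omega(n')}$ ideals of norm $n$, and all lie in the principal genus. Indeed, for $b=7$ there is only one genus. For $b=1,5$ the non-trivial genus character takes the value $(n/z)=(2/z)(-1/n')=1$ on them. Hence
\[
g(n,z)\geq h_z^{-1}\prod_{p\mid n'}\Big(1+\Big(\frac{-z}p\Big)\Big)\qquad(z\in\mathcal S_b,\ z\nmid n).
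\]
Expand the product and apply \eqref{PNT} to characters modulo $8n$. This gives
\[
\sum_{z\in\mathcal S_b,\ z\nmid n}\log z\prod_{p\mid n'}\Big(1+\Big(\frac{-z}p\Big)\Big)=\frac Z8+O\big(2^{\omega(n)}Z^{1-\delta}\log^2X\big)\geq\frac Z{10}.
\]
The lemma follows from $h_z\ll Z^{1/2}\log Z$ and $g\geq0$.
\end{proof}

Suppose that $n$ is as in Lemma \ref{genus} and that no form with $z\in\mathcal S_b$ represents it. Then $\sum_{z\in\mathcal S_b}f(n,z)\leq-Z^{2/5}$ by \eqref{split}. Since $(2m)^2\leq Z^{1/200}$, Lemma \ref{moment} shows that the number of such $n$ is
\[
\ll X(2m)^{2m}Z^{1/100-2m/15}\leq XZ^{1/100-m/8}.
\]
If instead $2^{\omega(n)}>Z^{\delta/2}$, then $\tau_B(n)\geq B^{\omega(n)}>Z^{\delta m}$. By \eqref{tauB} there are $O(XZ^{1/100-\delta m})$ such $n\leq X$. Finally, a form that represents $n$ also represents $4^jn$. So admitting multiples of $4$ costs at most a factor $\log X$. Altogether
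\[
E(X,Z)\ll XZ^{1/100-\delta m}\log X\leq XZ^{-\delta m/2}.
\]
Since $m\asymp\log U$, this is the required bound. Only prime $z$ were used.

\subsection{The lower bound for $E(X,Z)$}
We choose obstructing primes at random, following an idea of \cite{SV}. Put
\[
j=\lceil5\log Z\rceil,\qquad Y=(\log Z)^{3/\delta},\qquad V=X^{1/(3j)},\qquad H=\sum_{Y<p\leq V}\frac1p.
\]
Our choice of $c$ gives $V\geq Y^2$, so $H\geq1/2$. For every $1\leq z\leq Z$, \eqref{PNT} and partial summation give
\[
\sum_{Y<p\leq V}\frac{\chi_{-4z}(p)}p\ll Y^{-\delta}\log^2Z=o(1).
\]
The primes dividing $z$ contribute $o(1)$ to $H$.

Choose $p_1,\dots,p_j\in(Y,V]$ independently, giving $p$ probability $1/(pH)$. For each $z$ and $i$, the event $\chi_{-4z}(p_i)=-1$ has probability at least $1/3$. We have $Z(2/3)^j+j^2/(YH)\leq1/2$. So with probability at least $1/2$ the $p_i$ are distinct and every $z\leq Z$ has $\chi_{-4z}(p_i)=-1$ for some $i$. The products $b=p_1\cdots p_j\leq X^{1/3}$ obtained in this way satisfy
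\[
\sum_b\frac1b\geq\frac{H^j}{2\,j!}\geq\frac12\Big(\frac Hj\Big)^j.
\]
The integers $n=b\ell$ with $X^{1/2}<\ell\leq X/b$ are distinct. Each has $z(n)>Z$, because a prime with $\chi_{-4z}(p)=-1$ cannot divide $x^2+zy^2$ exactly once. Hence
\[
E(X,Z)\gg\frac X{\log X}\Big(\frac Hj\Big)^j.
\]
If $\log Z\leq(\log\log X)^2$, then $H\gg\log\log X$ and $j/H\ll U$. Otherwise $j/H\ll\log Z\leq U^2$. In both cases $\log(X/E(X,Z))\ll\log Z\log U$. This proves Theorem \ref{tail}.

\section{Proof of Theorem \ref{cutoff}}

In this section $Z=\beta\sqrt k\,2^k=(\log X)^{\log2+o(1)}$. Since $z(n)$ is square-free, we let $z$ range over square-free integers in $[1,Z]$.

\subsection{Reduction to independent primes}
The Sathe--Selberg theorem \cite[Theorem II.6.5]{Te} gives
\begin{equation}\label{SS}
\#\mathcal A(X,k)\sim\frac X{\log X}\frac{(\log\log X)^{k-1}}{(k-1)!}\qquad(k\sim\log\log X).
\end{equation}
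Choose $n$ uniformly in $\mathcal A(X,k)$. The multiples of $b$ in this set correspond to $\mathcal A(X/b,k-\Omega(b))$. Therefore
\begin{equation}\label{div}
\PP(b\mid n)\to\frac1b\quad(b\text{ fixed}),\qquad \PP(b\mid n)\ll\frac1b\quad(b\leq X^{1/2},\ \Omega(b)\leq2).
\end{equation}
For every $b$ we have trivially $\PP(b\mid n)\ll(\log X)/b$.

Put $Y=k^{100}$, and divide $(Y,\infty)$ into consecutive \emph{cells} $(t,t(1+k^{-2})]$. Here $k^2\leq t^{1/50}$. By the prime number theorem in short intervals, such a cell contains at least $t/(2k^2\log t)$ primes.

We use the Siegel--Walfisz theorem and its analogue for ideal classes \cite{Go}. They allow us to choose $T=\exp((\log X)^{o(1)})$, with $T>\log X$ and the exponent tending to zero slowly, so that the following holds for each fixed $A$. In every cell above $T$, with relative error $O(k^{-2})$,
\begin{itemize}
\item the primes are equidistributed among the reduced classes to any modulus at most $(\log X)^A$;
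\item for every $z$, the ideals of $\ZZ[\sqrt{-z}]$ whose norm is a prime in the cell are equidistributed among the classes of invertible ideals.
\end{itemize}
We call these cells, and the primes in them, \emph{large}.

A \emph{box} is a set $\{ap_1\cdots p_j:p_i\in I_i\}$. Here $a$ has no prime factor above $Y$, $j=k-\Omega(a)$, and $I_1<\dots<I_j$ are distinct cells. Different boxes are disjoint. Let $J$ be the number of large cells among the $I_i$. Fix a large constant $M$. We call the box \emph{typical} if it lies in $\mathcal A(X,k)$, if $k-J\leq M\log\log T$, and if
\begin{equation}\label{typ}
2^{\Omega(a)}\leq k^{1/10},\qquad\rad(a)\leq Y^M,\qquad\Omega(a)-\omega(a)\leq M,\qquad\sum_{p\mid a}\frac1p\leq M.
\end{equation}

\begin{lemma}\label{boxes}
The probability that $n$ lies in no typical box is at most $\varepsilon(M)+o(1)$, where $\varepsilon(M)\to0$ as $M\to\infty$.
\end{lemma}

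\begin{proof}
If $p,p'$ lie in the same cell, then $\PP(pp'\mid n)\ll(\log p)/(pp')$. By the Brun--Titchmarsh inequality, the sum of $1/p'$ over that cell is $O(1/(k^2\log p))$. So $n$ lies in a box with probability $1-O(1/k)$. This box lies in $\mathcal A(X,k)$ unless $n>X(1+k^{-2})^{-k}$, which has probability $o(1)$ by \eqref{SS}.

For fixed $P$ we have $\Omega(a)-\omega(a)\leq P^2$, unless $p^P\mid n$ for some $p\leq P$ or $p^2\mid n$ for some $P<p\leq Y$. By \eqref{div} these exceptions have probability $O(1/P)+o(1)$. Again by \eqref{div}, the quantities
\[
\omega(a),\qquad\log\rad(a),\qquad\sum_{p\mid a}\frac1p,\qquad\#\{p\leq2T:p\mid n\}
\]
have means $O(\log\log Y)$, $O(\log Y)$, $O(1)$ and $O(\log\log T)$. Markov's inequality completes the proof.
\end{proof}

We now fix a typical box and choose $n=am$ uniformly in it. Thus $m=p_1\cdots p_j$, where the $p_i$ are independent and uniform among the primes of their cells. Our estimates are uniform over typical boxes. We have
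\begin{equation}\label{sizes}
2^j=Z^{1+o(1)},\qquad2^J=Z^{1+o(1)},\qquad2^{1-j}Z\leq k,\qquad\PP(p_i\mid z)\leq k^{-90}.
\end{equation}
For the cells that are not large we use Linnik's device of applying the large sieve to a high power.

\begin{lemma}\label{LS}
Suppose that $I_i$ is not large and that $|c_p|\leq1$. Then
\[
|\EE\,c_{p_i}\chi_{-4z}(p_i)|\leq k^{-2}
\]
for all but at most $Z^{1/2}$ values of $z$.
\end{lemma}

\begin{proof}
Let $I_i$ begin at $t$ and contain $\Pi$ primes. Let $l$ be the least integer with $t^l\geq16Z^2$. On odd primes the $\chi_{-4z}$ agree with distinct primitive characters of conductor at most $4Z$. The large sieve \cite[Theorem 7.13]{IK} gives
\[
\sum_z\Big|\sum_{p\in I_i}c_p\chi_{-4z}(p)\Big|^{2l}\leq2(2t)^l\,l!\,\Pi^l.
\]
So there are at most $2(4lk^6\log t)^l$ exceptions. If $l=1$ this is $Z^{o(1)}$, since $t\leq T$. If $l\geq2$, then $\log t\leq2k$ and $l\leq\log Z/(20\log k)$. The number of exceptions is then at most $k^{9l}\leq Z^{1/2}$.
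\end{proof}

\subsection{From local to global representations}
Let $\mathcal L_z$ be the event that $(z,m)=1$ and that $n=x^2+zy^2$ is soluble in every $\ZZ_p$. Let $W$ be the number of $z$ for which $\mathcal L_z$ occurs.

\begin{lemma}\label{locglob}
We have $\PP(z(n)>Z)=\PP(W=0)+o(1)$.
\end{lemma}

\begin{proof}
Suppose first that $x^2+zy^2$ represents $n$ and that $(z,m)>1$. Then some $p_i$ divides $z$, and $\chi_{-4z}(p_i)\neq-1$ for every $i$. By Lemma \ref{LS} and \eqref{sizes}, this has probability $O(k^{-89}2^{-j})$ for all but $kZ^{1/2}$ values of $z$. For the remaining $z$ the large primes give the bound $O(2^{-J})$. The sum over $z$ is $o(1)$.

It remains to show that, for each $z$, the probability that $\mathcal L_z$ occurs while $x^2+zy^2$ fails to represent $n$ is $o(1/Z)$. Let $G$ be the group of classes of invertible ideals of $\ZZ[\sqrt{-z}]$. Then $|G|\leq Z^{1/2+o(1)}$. Write $n=n_0P_1\cdots P_J$, where the $P_i$ are the large primes, and condition on $n_0$.

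The event $\mathcal L_z$ requires every $P_i$ to split, which has probability $O(2^{-J})$. Condition on this as well. Choose at random one of the two ideals above $P_i$, and let $g_i$ be its class. Each value of $(g_1,\dots,g_J)$ has probability $(1+o(1))|G|^{-J}$. For an upper bound we may therefore treat the $g_i$ as independent and uniform.

If $\mathcal L_z$ occurs, some form in the principal genus represents $n$ \cite[Chapter 9, Theorem 1.3]{Ca}. Equivalently, $n$ is the norm of an invertible ideal whose class lies in the subgroup of squares $G^2$ \cite[\S\S3, 7]{Co}. Factoring this ideal, we find a class $g_0$ that contains an ideal of norm $n_0$ and satisfies $g=g_0g_1\cdots g_J\in G^2$. If $g=\prod_{i\in I}g_i^2$ for some $I\subset\{1,\dots,J\}$, then conjugating the ideals indexed by $I$ produces a principal ideal of norm $n$. In that case $n$ is represented.

We use the second moment argument of Erd\H os and R\'enyi \cite{ER}. Fix $g_0$. Then $g$ is independent of $g_1,\dots,g_{J-1}$. The products $\prod_{i\in I}g_i^2$, for non-empty $I\subset\{1,\dots,J-1\}$, are uniform on $G^2$ and pairwise independent. By Chebyshev's inequality, the probability that $g\in G^2$ but $g$ equals none of them is $O(|G|2^{-J})$.

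Every ideal of norm $n_0$ has the form $f\,(n',b+\sqrt{-z})$, where $n_0=f^2n'$ and $b^2\equiv-z\pmod{n'}$. As $z$ is square-free, there are at most $2\tau(n_0)^2\leq2\cdot4^{k-J}=Z^{o(1)}$ possibilities for $g_0$. The probability in question is therefore at most $Z^{o(1)}|G|4^{-J}\leq Z^{-3/2+o(1)}$.
\end{proof}

\subsection{The factorial moments}
Put $R=\rad(2a)$. For $u\in\widehat\ZZ^\times$, let $\phi_z(u)=1$ if $au=x^2+zy^2$ is soluble in $\ZZ_p$ for all $p\mid Rz$, and let $\phi_z(u)=0$ otherwise. This depends only on $u$ modulo $4Rz$. The event $\mathcal L_z$ occurs exactly when $\chi_{-4z}(p_i)=1$ for all $i$ and $\phi_z(m)=1$. Moreover
\begin{equation}\label{Hilbert}
\phi_z(u)=1\quad\Longrightarrow\quad\chi_{-4z}(u)=1.
\end{equation}
To see this, take a prime $\ell\equiv u\pmod{4Rz}$. The Hilbert symbol $(a\ell,-z)$ is $1$ at every place other than $\ell$, so by reciprocity it is also $1$ at $\ell$.

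Let $u$ have the Haar distribution on $\widehat\ZZ^\times$, and define
\[
\Lambda(u)=2^{1-j}\sum_z\phi_z(u).
\]

\begin{lemma}\label{facmom}
For fixed $r\geq1$,
\[
\EE\,W(W-1)\cdots(W-r+1)=(1+o(1))\,\EE\,\Lambda(u)^r+o(1).
\]
\end{lemma}

\begin{proof}
Let $z_1,\dots,z_r$ be distinct, and put $D=4Rz_1\cdots z_r\leq(\log X)^{r+1}$. The characters $\chi_{-4z_1},\dots,\chi_{-4z_r}$, taken modulo $D$, generate a group $\mathcal Y$. Let its order be $2^s$ and its common kernel be $H\subset(\ZZ/D\ZZ)^\times$. By \eqref{Hilbert}, $\Phi=\phi_{z_1}\cdots\phi_{z_r}$ is supported on $H$. So the events $\mathcal L_{z_1},\dots,\mathcal L_{z_r}$ all occur exactly when $p_1,\dots,p_{j-1}\in H$ and $\Phi(m)=1$. The large prime $p_j$ is equidistributed modulo $D$. Hence
\begin{equation}\label{joint}
\PP(\mathcal L_{z_1}\cap\dots\cap\mathcal L_{z_r})=(1+o(1))\,\EE\,\Phi(u)\prod_{i<j}\PP(p_i\in H).
\end{equation}
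For large $p_i$ we have $\PP(p_i\in H)=2^{-s}+O(k^{-2})$. So \eqref{joint} is always at most $Z^{-s+o(1)}$.

Suppose that $s<r$. After reordering, the first $s$ characters generate $\mathcal Y$, and $z_1,\dots,z_s$ determine the tuple up to $O(1)$ choices. The number $-z_{s+1}\prod_{i\in I}(-z_i)$ is a square for some $I\subset\{1,\dots,s\}$. Here $|I|$ is odd, and $|I|\neq1$ because the $z_i$ are distinct. By the divisor bound, there are at most $Z^{(|I|+1)/2+o(1)}\leq Z^{|I|-1+o(1)}$ choices of $(z_i)_{i\in I}$. So there are at most $Z^{s-1+o(1)}$ such tuples, and they contribute $o(1)$.

Call a tuple \emph{good} if $s=r$ and $|\EE\chi(p_i)|\leq k^{-2}$ for all non-trivial $\chi\in\mathcal Y$ and all cells $I_i$ that are not large. Apply Lemma \ref{LS} to one variable occurring in $\chi$, with the others fixed. This shows that only $O(kZ^{r-1/2})$ tuples with $s=r$ are not good. They also contribute $o(1)$.

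For a good tuple, orthogonality and \eqref{sizes} give $\PP(p_i\in H)=2^{-r}+O(k^{-2})$ for every $i$. Then \eqref{joint} equals $(1+o(1))2^{r(1-j)}\EE\,\Phi(u)$. We have $2^{r(1-j)}=Z^{-r+o(1)}$. Only $O(kZ^{r-1/2})$ tuples are not good, even counting those with repeated entries. So we may extend the sum to all tuples with error $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cutoff}]
By Lemma \ref{facmom} and Lemma \ref{Lam} in Appendix \ref{app}, the $r$th factorial moment of $W$ is $\beta^r\EE\,\Sg(au)^r+o(1)$. Also $\beta^r\EE\,\Sg(au)^r/r!\to0$ as $r\to\infty$, uniformly over typical boxes. Compare the Bonferroni inequalities with the Taylor expansion of $e^{-x}$, and use Lemma \ref{locglob}. On each typical box this gives
\[
\PP(z(n)>Z)=\EE\,e^{-\beta\Sg(au)}+o(1).
\]
We average over the boxes and let $M\to\infty$ in Lemma \ref{boxes}. The same formula then holds for $n$ uniform in $\mathcal A(X,k)$, where $a$ is the $Y$-smooth part of $n$ and $u$ is independent of $n$.

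It remains to show that $\Sg(au)$ tends in distribution to $\Sg(\xi)$, with $\xi$ uniform in $\widehat\ZZ$. Fix $P\geq2$. By \eqref{div}, the components of $au$ at the primes $p\leq P$ tend jointly to those of $\xi$. Outside an event of probability $O(1/P)$ we have $v_p(a)\leq1$ for all $p>P$. By \eqref{sigma}, the logarithm of the product over $p>P$ in $\Sg(au)$ is then
\[
\sum_{p>P,\ p\nmid a}\frac{(au/p)}{2p}+O\Big(\frac1P+\sum_{p>P,\ p\mid a}\frac1p\Big).
\]
Given $a$, the signs $(au/p)$ are independent and uniform. Together with \eqref{div}, this shows that the expression has mean absolute value $O(P^{-1/2})$. Letting $X\to\infty$ and then $P\to\infty$ completes the proof.
\end{proof}

\appendix

\section{The random Euler product}\label{app}

We need the following case of \cite[Lemma 1]{FI}. Fix $A>0$. Let $\chi$ be a character modulo $q$, let $(b,q)=1$, and suppose that $b,q\leq(\log t)^A$. Then
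\begin{equation}\label{FI}
\sum_{\substack{g\leq t\\(g,b)=1}}\frac{\mu^2(g)\chi(g)}{\tau(g)}
=1_{\chi=\chi_0}\frac{\mathfrak c(bq)\,t}{\sqrt{\log t}}\Big(1+O\Big(\frac{\log\log t}{\log t}\Big)\Big)+O\Big(\frac t{(\log t)^A}\Big),
\end{equation}
where
\[
\mathfrak c(b)=\frac1{\sqrt\pi}\prod_p\Big(1+\frac1{2p}\Big)\Big(1-\frac1p\Big)^{1/2}\cdot\prod_{p\mid b}\Big(1+\frac1{2p}\Big)^{-1}.
\]

\begin{lemma}\label{Lam}
Suppose that $a$ satisfies \eqref{typ}. Then $\EE\,\Sg(au)^r\leq(C_M\log2r)^r$ for all integers $r\geq1$, where $C_M$ depends only on $M$. For fixed $r$ we have, uniformly in $a$,
\[
\EE\,\Lambda(u)^r=\beta^r\,\EE\,\Sg(au)^r+o(1).
\]
\end{lemma}

\begin{proof}
Condition on the components of $u$ at the primes dividing $R$. For $p\nmid R$ the signs $\epsilon_p=(au/p)$ are independent and uniform. By \eqref{sigma} and \eqref{typ},
\[
\Sg(au)\ll_M\exp\Big(\sum_{p\nmid R}\frac{\epsilon_p}{2p}\Big).
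\]
The first assertion follows, since
\[
\prod_p\cosh\frac r{2p}\leq\exp\Big(\sum_{p\leq r}\frac r{2p}+\sum_{p>r}\frac{r^2}{8p^2}\Big).
\]

For the second, write $z=z_0z_1$ with $z_0\mid R$ and $(z_1,R)=1$. Then
\[
\phi_z(u)=w_{z_0}(z_1)\prod_{p\mid z_1}\frac{1+\epsilon_p}2,
\]
where $w_{z_0}:(\ZZ/4R\ZZ)^\times\to\{0,1\}$ records solubility at the primes dividing $R$. Expand $w_{z_0}=\sum_\chi\widehat w_{z_0}(\chi)\chi$ in characters modulo $4R$. We have $|\widehat w_{z_0}(\chi)|\leq1$, and the Chinese remainder theorem gives
\begin{equation}\label{locdens}
\sum_{z_0\mid R}\frac{\widehat w_{z_0}(\chi_0)}{z_0}=\prod_{p\mid R}\sigma_p(au).
\end{equation}
Let $b$ run over square-free integers coprime to $R$, and put $\epsilon_b=\prod_{p\mid b}\epsilon_p$. These random variables are orthonormal, and
\[
\Lambda(u)=2^{1-j}\sum_{z_0\mid R}\sum_\chi\widehat w_{z_0}(\chi)\sum_b\frac{\epsilon_b\chi(b)}{\tau(b)}\sum_{\substack{g\leq Z/(z_0b)\\(g,b)=1}}\frac{\mu^2(g)\chi(g)}{\tau(g)}.
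\]
There are $k^{O_M(1)}$ pairs $(z_0,\chi)$, and the innermost sum has absolute value at most $Z/b$. For a large fixed $A$, the terms with $b>k^{2A}$ therefore have $L^2$-norm $O(k^{O_M(1)-A})$.

For $b\leq k^{2A}$ we have $\log(Z/(z_0b))=k\log2+O(\log k)$, and we apply \eqref{FI} with a sufficiently large exponent. Its last error term contributes $O(k^{-A})$. Its relative error term contributes $O(2^{\Omega(a)}k^{-1}\log^3k)=O(k^{-1/2})$, and so does replacing $\log(Z/(z_0b))$ by $k\log2$. In the main term we complete the sum over $b$, at the cost of another term of $L^2$-norm $O(k^{O_M(1)-A})$. By \eqref{locdens} and \eqref{sigma}, the main term becomes
\[
\frac{2^{1-j}Z}{\sqrt{k\log2}}\,\mathfrak c(R)\prod_{p\mid R}\sigma_p(au)\prod_{p\nmid R}\Big(1+\frac{\epsilon_p}{2p+1}\Big)=\beta\,\Sg(au).
\]
Thus
\[
\Lambda(u)=\beta\,\Sg(au)+O(k^{-1/2})+\Xi,\qquad\|\Xi\|_2\ll k^{O_M(1)-A}.
\]
We have $0\leq\Lambda\leq k$ by \eqref{sizes}, so the first assertion gives $\|\Xi\|_{2r}\ll k$. Hence $\EE|\Xi|^r\leq\|\Xi\|_2\|\Xi\|_{2r}^{r-1}=o(1)$ if $A$ is large in terms of $M$ and $r$. So $\Lambda(u)-\beta\Sg(au)$ tends to zero in $L^r$, and the second assertion follows.
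\end{proof}

\end{document}
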